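# Stability of epipelagic L-packets in small residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaletha proved stability and endoscopic transfer for his epipelagic L-packets when p ≥ (2+e)n. Here e is the absolute ramification index of the base field and n is the dimension of a faithful representation. We remove this hypothesis entirely for stability and for transfer between inner forms. We prove that the simple supercuspidal L-packets of Gross and Reeder are stable for every p. We also prove the endoscopic character identities at all very good primes for which Kaletha's packets are defined, with no condition on e. The main tool is a gap principle: a virtual character that is nearly stable on the elliptic set is exactly stable there.

## 1. Results

Let F be a finite extension of ℚ_p, with ramification index e_F and residue field k of order q. Let G be a connected reductive F-group that splits over a tame extension.

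Suppose G is quasi-split and φ is an epipelagic parameter [K, Conditions 4.1.1]. Inertia then acts on a maximal torus of Ĝ through a regular elliptic element of some order m. Assuming p ∤ 2m, Kaletha constructs for each inner twist G′ a packet Π_φ(G′) of supercuspidal representations of depth 1/m. With e(G′) the Kottwitz sign, put

$$S\Theta_{\varphi,G'}=e(G')\sum_{\pi\in\Pi_\varphi(G')}\Theta_\pi .$$

### Previous results

Stability and the endoscopic identities are proved in [K, Theorems 5.2.1, 5.4.1] for

$$p\ge(2+e_F)\,n_G,\tag{1}$$

where n_G is the least dimension of a faithful representation of G. This bound makes the exponential converge on all topologically nilpotent elements. Kaletha [K19] and Fintzen–Kaletha–Spice [FKS, §4.4] enlarged the class of parameters to all regular supercuspidal ones, but kept this convergence hypothesis. For E₈, (1) requires p ≥ 744. For any fixed p, it fails over all sufficiently ramified fields.

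For simple supercuspidal packets, [K13] proves stability on an open set of elements under milder restrictions on p. For classical groups, the endoscopic classification gives results at small primes [O, HO, AHKO, T].

Fu [Fu] showed, for all p, that a non-empty elliptic Fargues–Scholze packet supports some non-zero stable combination of characters. Kazhdan–Varshavsky [KV25] gave an endoscopic refinement. Cotner–Feng [CF] compare Fargues–Scholze parameters of Yu's representations with explicit parameters. To my knowledge, these results do not give the stability of the explicit sums considered here.

### New results

**Theorem A.** *Let φ be epipelagic, with p ∤ 2m and F arbitrary. For all inner twists G′, G″ and all related strongly regular elements γ′ ∈ G′(F), γ″ ∈ G″(F),*

$$S\Theta_{\varphi,G'}(\gamma')=S\Theta_{\varphi,G''}(\gamma'').$$

Thus the packets are stable whenever they are defined, including at the bad primes 3 and 5.

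**Theorem B.** *Let G be split, simple and simply connected, with p and F arbitrary. Let Π be the G_ad(F)-orbit of a simple supercuspidal representation [GR, §9]. Then Σ_{π∈Π} Θ_π is stable, and every stable linear combination of these characters is a multiple of it. In particular, every simple supercuspidal representation of G₂, F₄ or E₈ over any p-adic field has a stable character.*

This includes p = 2 and primes dividing the Coxeter number, where the construction of [K] does not apply.

Recall that p is *very good* if it is good for the root system and does not divide n for any factor of type A_{n−1}.

**Theorem C.** *Let φ be epipelagic, with p ∤ 2m, p very good for G, and F arbitrary. Suppose φ = ᴸη∘φ^H for a tame extended endoscopic triple (H, s, ᴸη). In the notation of [K, §§5.1, 5.4], for every extended pure inner twist G^b and every strongly regular γ ∈ G^b(F),*

$$\Theta^s_{\varphi,b}(\gamma)=\sum_{\gamma^H}\Delta(\gamma^H,\gamma)\,\frac{D^H(\gamma^H)^2}{D^{G^b}(\gamma)^2}\,S\Theta_{\varphi^H}(\gamma^H).$$

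For E₈ this holds for all p ≥ 7.

I do not prove the endoscopic identities at primes that are not very good. Nor do I treat all wild epipelagic representations, or fields of positive characteristic.

### Method

Theorems A and B use no logarithm. The character formula of Hansen–Kaletha–Weinstein shows that stable averaging has bounded denominators (§3). The idea of applying their formula to stability comes from [Fu], where it is credited to Scholze. A Fourier transform over the residue field shows that our characters are nearly stable over large unramified extensions, so they are exactly stable there (§§4–5). The Grothendieck trace formula then returns us to F.

Theorem C is proved differently. It replaces the steps of Kaletha's proof that use (1), by means of a quasi-logarithm in the spirit of Kazhdan–Varshavsky [KV12].

We use the following theorem to restrict attention to elliptic elements.

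**Arthur's theorem** [A, Theorems 6.1, 6.2]. *Let Θ be a linear combination of supercuspidal characters with a common central character. If Θ is stable on the strongly regular elliptic set, then it is stable. Let Θ^H be such a stable combination on an elliptic endoscopic group, for example the quasi-split inner form. If the transfer identity between Θ^H and Θ holds on the elliptic set, then it holds everywhere.*

From now on, "elliptic element" means strongly regular elliptic element.

## 2. Stable pairs

Let L be the completed maximal unramified extension of F, with Frobenius σ. Let F_n ⊂ L have degree n over F and residue field k_n. Fix a non-trivial character ψ of k, and put ψ_n = ψ∘tr_{k_n/k}. Identify $\bar{\mathbb Q}_\ell$ with ℂ.

By Steinberg's theorem, H¹(L,·) vanishes on connected groups. So an inner twist G′ is the group G_L with a new Frobenius σ′ = Ad(b)σ, where b ∈ G_ad(L). Also, for every maximal L-torus T,

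$$G(L)=G_{sc}(L)\,T(L),\qquad G_{ad}(L)=G_{sc}(L)\,T_{ad}(L).\tag{2}$$

Fix m ≥ 2 and put r = 1/m. A point y of the reduced building of G_L has *level m* if all jumps of the Moy–Prasad filtration at y lie in rℤ. For such y put

$$U_y=G(L)_{y,0+}=G(L)_{y,r},\qquad V_y=U_y/G(L)_{y,r+}.$$

Then V_y is a $\bar k$-vector space, with dual $\mathfrak g^*(L)_{y,-r}/\mathfrak g^*(L)_{y,0}$. The connected reductive quotient 𝖦_y of G_sc(L)_y acts on both spaces. A vector is *stable* if it has closed orbit and finite stabilizer. The weights of a stable vector lie in no closed half-space.

A *stable pair* is a pair o = (y, μ), with y of level m and μ ∈ V_y^* stable. An *orbit* will mean a σ-stable G_ad(L)-orbit O of stable pairs. Given G′, write O(F) = O^{σ′} and U_y(F) = U_y^{σ′}. For o = (y, μ) ∈ O(F), let χ_o be the character ψ∘μ of U_y(F), extended by zero to G′(F). For elliptic γ ∈ G′(F) put

$$\Theta_O(\gamma)=\sum_{o\in O(F)}\chi_o(\gamma).$$

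The sum is finite by Lemma 3 below. We consider two kinds of orbits.

* **Alcove type.** The point y lies in the interior of an alcove, so 𝖦_y is a torus. There is no condition on p.

* **Toral type.** Here p ∤ 2m, and y is the point attached to a maximal L-torus S that is elliptic over L and splits over the extension E/L of degree m. Over E the point y is hyperspecial. Let 𝗀 ⊃ 𝗌 be the corresponding reductions of the Lie algebras of G and S, and let θ generate Gal(E/L). Then V_y is the eigenspace 𝗀₁ of θ for a primitive m-th root of unity ζ. Extend μ by zero on the other eigenspaces. We require that μ vanish on the root spaces, that μ(H_α) ≠ 0 for all roots α, and that μ have trivial stabilizer in the Weyl group W.

Theorems A and B will follow from the next result.

**Theorem D.** *Let O be of alcove type or toral type. For related elliptic elements γ′ ∈ G′(F) and γ″ ∈ G″(F) of inner twists of G,*

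$$e(G')\,\Theta_O(\gamma')=e(G'')\,\Theta_O(\gamma'').$$

This is trivial for tori, so in proving it we assume that G is not a torus. The first lemma is the argument of Reeder–Yu [RY, §2].

**Lemma 1.**

(a) *If γ ∈ U_y has stable image in V_y and γ ∈ G(L)_{y′,r}, then y′ = y. The same holds for elements of 𝔤\*(L)_{y,−r} with stable image in V_y^\*.*

(b) *If o ≠ o′ in O(F), then χ_o and χ_{o′} differ on the intersection of their supports.*

*Proof.* Choose an apartment containing y and y′, and suppose that ν = y′ − y is non-zero. The image of G(L)_{y,r} ∩ G(L)_{y′,r} in V_y is the sum of the weight spaces on which ν ≥ 0. This contains no stable vector, which proves (a). The dual statement is proved in the same way.

For (b), let y, y′ be the points underlying o, o′. We may assume y ≠ y′. The image of G′(F)_{y,r} ∩ G′(F)_{y′,r+} in V_y spans the weight spaces on which ν > 0. The character χ_{o′} is trivial on this subgroup. A stable μ cannot vanish on these weight spaces. ∎

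**Lemma 2.** *The group G_sc(L) is transitive on O. For each G′ the set O(F) is non-empty, and its projection to the building is a single G′(F)-orbit.*

*Proof.* Let (y, μ) ∈ O. Lift μ to a regular semisimple element of 𝔤\*(L), with centralizer T. By Lemma 1(a), T_ad(L) fixes (y, μ). Transitivity follows from (2).

A closed σ′-stable alcove is a fundamental domain for G_sc(L). Its unique point in the orbit of y is therefore σ′-fixed. The remaining assertions follow from Lang's theorem, since the stabilizer of this point in G_sc(L) is a connected parahoric. ∎

**Lemma 3.** *Let γ ∈ G′(F) be elliptic with centralizer T, and let N be the degree of the splitting field of T. The sum Θ_O(γ) is finite, and it is locally constant on T(F) near γ. Let Θ_{O,n} be the same sum formed with F_n and ψ_n. There are finitely many integers m_i and numbers α_i ∈ ℂ^× with*

$$\Theta_{O,n}(\gamma)=\sum_i m_i\alpha_i^{\,n}\quad\text{for all $n$ prime to $N$}.$$

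*Proof.* Work in the building over the compositum of L and the splitting field of T. The fixed points of γ lie within a bounded distance of the apartment of T. To see this, write a point as t·u·a, with t ∈ T, with u in the unipotent radical of a Borel subgroup containing T, and with a in a fixed bounded part of the apartment. If γ fixes the point, then γ⁻¹u⁻¹γu is bounded. The map u ↦ γ⁻¹u⁻¹γu is an automorphism of varieties, so u is bounded. The bound is locally uniform in γ.

Nearest-point projection to the apartment is Galois-equivariant. For n prime to N, the apartment has a unique point fixed by the Weil group of F_n, and this point does not depend on n. So all points fixed by both γ and σ′ⁿ lie in one bounded set, independent of n. This gives finiteness and local constancy.

The points of this bounded set in the orbit of y lie in a σ′-stable finite union of Schubert varieties in the Witt vector flag variety G_sc(L)/G_sc(L)_y. This union is the perfection of a projective k-scheme [BS]. The pairs (y′, μ) ∈ O with y′ in this union and γ ∈ U_{y′} therefore form the perfection X of a k-scheme of finite type. The function h(y′, μ) = μ(γ) is regular on X, and

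$$\Theta_{O,n}(\gamma)=\sum_{x\in X(k_n)}\psi_n(h(x)).$$

Now apply the Grothendieck trace formula. ∎

**Lemma 4.** *It suffices to prove Theorem D when the centre Z of G is connected and anisotropic over L.*

*Proof.* By local constancy we may assume that γ′ and γ″ have strongly regular images in the adjoint group.

The splitting field of the quasi-split form of G has ramification index dividing m, since y has level m. Embed Z in a torus Z₁ split by this field, and put G₁ = (G × Z₁)/Z. Then y has level m for G₁. In positive depth, the filtration of G is induced from that of G₁, so V_y ⊂ V_{1,y}.

Every extension of μ to V_{1,y} is stable and of the same type. Let O₁ run over the σ-stable orbits of such extensions. By Lemma 2 these are exactly the orbits with a rational point, for any inner twist, so they are finite in number. On G′(F) we have

$$\sum_{O_1}\Theta_{O_1}=q^{\dim V_{1,y}-\dim V_y}\,\Theta_O .$$

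So we may assume that Z is connected.

Let A be the maximal L-split subtorus of Z. The group U_y surjects onto its analogue for G/A, with kernel A(L)_{0+} = A(L)_1. Since r < 1, the space V_y is unchanged. Topologically unipotent elements of A(L) lie in A(L)_{0+}. Hence, on topologically unipotent elements, Θ_O is the pullback of its analogue for G/A. On other elements it vanishes. So we may replace G by G/A. ∎

**In §§3–5 we assume that Z is connected and anisotropic over L.**

Under this assumption the group Stab_{G(L)}(o)/U_y is finite, say of order a. For o ∈ O(F) put

$$a_o=[\mathrm{Stab}_{G'(F)}(o):U_y(F)],\qquad \pi_o=\text{c-Ind}_{U_y(F)}^{G'(F)}\chi_o .$$

The integer a_o divides a. By Lemma 1(b) and Mackey theory [RY, §2], π_o is a finite sum of irreducible supercuspidal representations and dim End(π_o) = a_o. Moreover, π_o and π_{o′} are disjoint unless o and o′ are G′(F)-conjugate. The Frobenius formula gives, on the elliptic set,

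$$\Theta_O=\sum_{o\in O(F)/G'(F)}a_o^{-1}\,\Theta_{\pi_o}.\tag{3}$$

These facts do not use connectedness of Z.

## 3. A gap principle

For b in the finite set H¹(F_n, G), let G_b be the corresponding pure inner form. Let 𝒞_n be the disjoint union over b of the sets of elliptic conjugacy classes of G_b(F_n).

A point of 𝒞_n is represented by a pair (b, γ) in G(L)² with bσⁿ(γ)b⁻¹ = γ. Let T be the centralizer of γ. The *stable class* of this point consists of the classes of the pairs (tb, γ) with t ∈ T(L). It is a torsor under the finite group H¹(F_n, T) = X_*(T)_{Γ_n}, where Γ_n is the absolute Galois group of F_n.

Give 𝒞_n the elliptic measure. Locally this is |det(1 − Ad γ | 𝔤/𝔱)| dγ, where dγ is the probability Haar measure on T(F_n). For a function f on 𝒞_n, let f^{st} be its average over stable classes. The map f ↦ f^{st} is an orthogonal projection of L²(𝒞_n).

Let Λ_n be the group of functions on 𝒞_n whose restriction to each G_b is the character of a virtual representation of finite length. We use two known theorems.

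* **Integrality** [SS, §III.4]. The elliptic inner product of two characters is the Euler–Poincaré characteristic of their Ext groups. So ‖f‖² ∈ ℤ for all f ∈ Λ_n.

* **Hecke operators** [HKW, Definition 3.2.7, Theorem 6.5.2]. Let ρ be a representation of Ĝ, and view its weights as cocharacters of T. The operator
$$(\mathcal T_\rho f)(c)=\sum_{\nu\in X_*(T)}\dim\rho[\nu]\;f(\nu\cdot c)$$
preserves Λ_n. Indeed, for irreducible ρ it sends a character of one pure inner form, up to an overall sign, to the character of the corresponding virtual representation in the cohomology of a space of local shtukas.

**Proposition 5.** *There is an integer C ≥ 1, independent of n, such that C·f^{st} ∈ Λ_n for all f ∈ Λ_n. Consequently, each of ‖f^{st}‖ and ‖f − f^{st}‖ is either 0 or at least 1/C.*

*Proof.* Choose a faithful self-dual representation ρ. On a stable class, 𝒯_ρ is convolution on a torsor under X_*(T)_{Γ_n}. It is diagonalized by the characters κ ∈ T̂^{Γ_n} of this group, with eigenvalues tr ρ(κ). Since ρ is faithful and κ has finite order, the eigenvalue dim ρ occurs only for κ = 1.

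Let w be the product of |W| and the degree of the splitting field of the quasi-split form of G. The group Γ_n acts on X_*(T) through a group of order dividing w. The norm map of that group is zero, because T is anisotropic. So w kills X_*(T)_{Γ_n}, and κ^w = 1.

The values of tr ρ on the non-trivial w-torsion points of T̂ form a finite Galois-stable set of algebraic integers. This set does not depend on n or T. Let Q ∈ ℤ[t] be the monic polynomial with these roots. Then

$$Q(\mathcal T_\rho)f=Q(\dim\rho)\,f^{st}.$$

Take C = |Q(dim ρ)|. The last assertion follows from integrality. ∎

## 4. The Fourier transform of a stable orbit

Fix a σ-fixed point y underlying O. Write V = V_y and 𝖧 = G(L)_y/U_y. Then 𝖧 is an algebraic group whose identity component is isogenous to 𝖦_y. For v ∈ V, let A_v be its stabilizer in 𝖧.

By Lemma 2, the fibre 𝖮 ⊂ V\* of O over y is a single closed 𝖦_y-orbit, and it is stable under 𝖧. Its dimension is d = dim 𝖧.

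Let K be the 𝖧-equivariant complex on V with stalks

$$K_v=R\Gamma_c\big(\mathsf O,\mathcal L_\psi(\mu(v))\big).$$

The shift K[d + dim V] is the Fourier–Deligne transform of the constant perverse sheaf on 𝖮. It is therefore a geometrically irreducible perverse sheaf [La, §1.3].

If γ ∈ U_y has stable image v, then its centralizer in G(L) fixes y, by Lemma 1(a). So the centralizer maps to A_v.

**Lemma 6.** *There is an 𝖧-stable open set V° ⊂ V of stable vectors such that:*

(i) *K is not zero on V°;*

(ii) *if γ ∈ U_y is strongly regular with image v ∈ V°, then its centralizer T(L) surjects onto A_v.*

*Proof.* By (2), we have G(L)_y = G_sc(L)_y·T(L) for such γ. So any 𝖦_y-stable set of stable vectors is 𝖧-stable. For the same reason, in (ii) it suffices to lift the stabilizer of v in 𝖦_y to elements commuting with γ.

**Alcove type.** Let V° be the set of all stable vectors. It is non-empty, because the weights of V are the negatives of those of V\*.

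The non-zero weights of V are gradients of simple affine roots. Any proper subset of these gradients lies in a closed half-space, so all of them occur in a stable vector v. An element of the torus 𝖦_y that fixes v is thus killed by all relative roots. Its Teichmüller lift is central. This proves (ii).

For v ∈ V°(k_n), the Frobenius trace on K_v is a sum of |𝖮(k_n)| roots of unity of order dividing p. The number |𝖮(k_n)| is the order of a finite torus, so it is prime to p. The sum is therefore non-zero modulo the prime above p. This proves (i).

**Toral type.** Let 𝗌₁ = 𝗌 ∩ 𝗀₁, and let μ ∈ 𝖮 be as in the definition of toral type.

*Step 1: no dα vanishes on 𝗌₁.* The roots α with dα|𝗌₁ = 0 form a θ-stable root subsystem. Suppose it has an irreducible component Ψ. Let θ^c, with c dividing m, generate the stabilizer of Ψ. For α ∈ Ψ put

$$h=\sum_{i=0}^{m/c-1}\zeta^{-ci}\theta^{ci}\alpha^\vee\in\mathbb Z\Psi^\vee\otimes\bar k,\qquad h'=\sum_{i=0}^{c-1}\zeta^{-i}\theta^ih\in\mathsf s_1 .$$

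Since μ(h′) = m·μ(H_α) ≠ 0, we have h ≠ 0. Distinct components are orthogonal, so dβ(h) = dβ(h′) = 0 for all β ∈ Ψ.

The common kernel of these dβ on $\mathbb Z\Psi^\vee\otimes\bar k$ is $\mathrm{Tor}(\pi,\bar k)$, where π is the fundamental group of Ψ. As p is odd, this is non-zero only in types A and E₆, and there automorphisms of Ψ act on it by ±1. Since θ^c h = ζ^c h, we get ζ^{2c} = 1, and hence θ^{2c} = 1.

By ellipticity, θ^c has no non-zero fixed vector in the real span of Ψ. So it acts there by −1. It follows that ζ^c = −1 and h = 2α^∨. But then dα(h) = 4 ≠ 0, a contradiction.

*Step 2: definition of V°.* An element of W^θ that acts trivially on 𝗌₁ fixes μ, so it is trivial. Let 𝗌° be the set of v ∈ 𝗌₁ with all dα(v) ≠ 0 and with trivial stabilizer in W^θ. By Step 1 it is a non-empty open subset of 𝗌₁.

Put V° = 𝖦_y·𝗌°. This set is stable under scalars. It is open, because [Lie 𝖦_y, v] + 𝗌₁ = V for v ∈ 𝗌°.

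Let $\tilde{\mathsf G}\supset\mathsf S$ be the reductions of G_sc and S_sc over E, so that $\mathsf G_y=\tilde{\mathsf G}^\theta$. The stabilizer of v ∈ 𝗌° in $\tilde{\mathsf G}$ has identity component 𝖲. Its stabilizer in 𝖦_y is therefore the finite group 𝖲^θ.

Since 1 − θ is surjective on 𝖲, the image of 𝖦_y in $\tilde{\mathsf G}/\mathsf S$ is the closed set of θ-fixed points. Since v is semisimple, the orbit map $\tilde{\mathsf G}/\mathsf S\to\mathsf g$ is finite. So 𝖦_y·v is closed, and v is stable.

*Step 3: proof of (ii).* We may take v ∈ 𝗌°. Then ad(v) is bijective on the sum of the root spaces. Successive approximation along the Moy–Prasad filtration therefore conjugates γ into S(L) by an element of U_y. The Teichmüller lifts of elements of 𝖲^θ commute with this conjugate.

*Step 4: proof of (i).* Suppose K vanishes on V°. Fourier transform is t-exact, so the integral form of K is a shifted torsion-free perverse sheaf. It also vanishes on V°. We may thus pass to finite coefficients, as in [B].

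Let 𝓡 be the complex on V° × 𝔸¹ whose stalk at (v, x) is the compactly supported cohomology of {μ′ ∈ 𝖮 : μ′(v) = x}. Its Fourier transform in x has stalk K_{tv} at (v, t), up to shift, so it is supported on t = 0. By Fourier inversion, 𝓡 is pulled back from V°. Every covector in its singular support therefore has zero dx-component.

On the other hand, extend the constant sheaf on 𝖮 by zero to the projective completion of V\*. Over V\*, its singular support is the conormal bundle of 𝖮. Up to shift, 𝓡 is a smooth pullback of its Radon transform. Singular support is compatible with smooth pullback, and away from the zero section the Radon transform acts on it by the Legendre transform [B, Theorem 1.4(i), Lemma 3.3].

Any v ∈ 𝗌° annihilates the tangent space [Lie 𝖦_y, μ] of 𝖮 at μ. So the singular support of 𝓡 contains, at the point (v, μ(v)), the differential of the function (v′, x) ↦ μ(v′) − x. This covector has non-zero dx-component, a contradiction. ∎

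## 5. Proof of Theorem D

Let f_n be the function on 𝒞_n that equals e(G_b)Θ_{O,n} on G_b(F_n). By (3), a·f_n ∈ Λ_n, and a does not depend on n.

### Step 1: a dichotomy on generic classes

By Lemma 2, G(L)_y surjects onto the inertia coinvariants π₁(G)_I. So every class in H¹(F_n, G) has a representative b ∈ G(L)_y. We have e(G_b) = e(G_{F_n})·sgn(b), where sgn: 𝖧 → π₁(G)_I → {±1} is the parity of the pairing with the sum of the positive roots (see the proof of [K, Proposition 3.2.2]).

Let Y be the support of K. It is geometrically irreducible, and it meets V° by Lemma 6(i). Choose a non-empty smooth 𝖧-stable open set Y° ⊂ Y ∩ V°, defined over k, with two properties:

* K is a shift of a local system 𝓛 on Y°;
* the groups A_v form a finite étale group scheme over Y°, after perfection.

The local system 𝓛 is geometrically irreducible. Twist its equivariant structure by sgn. Averaging over the groups A_v is then an idempotent endomorphism of 𝓛. By Schur's lemma it is either 1 or 0.

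Let 𝒞_n° be the set of classes of pairs (b, γ) with b ∈ G(L)_y and with γ ∈ U_y mapping to some v ∈ Y°. It is a union of stable classes, since the centralizer of such a γ fixes y.

By Lemma 1(a), only pairs lying over y contribute to f_n(b, γ). So, up to a sign depending only on n, the value f_n(b, γ) is the trace of the b-twisted Frobenius on 𝓛_v. By Lemma 6(ii), averaging over the pairs (tb, γ) inserts the averaging idempotent of A_v into this trace. Hence one of the following holds:

$$f_n^{st}=f_n\ \text{ on }\mathcal C_n^\circ\text{ for all }n,\qquad\text{or}\qquad f_n^{st}=0\ \text{ on }\mathcal C_n^\circ\text{ for all }n.\tag{4}$$

### Step 2: the other classes carry little mass

Fix b ∈ G(L)_y. In this step, k_n-points are taken with respect to bσⁿ. Put

$$\Phi(v)=\sum_{\mu\in\mathsf O(k_n)}\psi_n(\mu(v)).$$

Irreducible supercuspidal characters are orthonormal for the elliptic inner product. So (3), Lemma 2 and the finite Plancherel formula give

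$$\|f_n|_{G_b}\|^2=\sum_{o}\frac1{a_o}=\frac{|\mathsf O(k_n)|}{|\mathsf H(k_n)|}=\frac{1}{|\mathsf H(k_n)|\,|V(k_n)|}\sum_{v\in V(k_n)}|\Phi(v)|^2.\tag{5}$$

Let Ω be the preimage of Y°(k_n) in U_y(F_n). Its strongly regular elements are elliptic, since their centralizers are bounded. For γ ∈ Ω and g ∈ G_b(F_n), Lemma 1(a) shows that g⁻¹γg ∈ Ω exactly when g fixes y. The Weyl integration formula now shows that the classes meeting Ω contribute exactly the terms with v ∈ Y°(k_n) to (5).

Stratify Y ∖ Y° by 𝖧-stable k-subvarieties adapted to K. Since K[d + dim V] is an intersection complex, the stalks of K on a stratum of dimension δ lie in degrees at most d + dim V − δ − 1. By Deligne's bound on weights,

$$|\Phi(v)|^2=O\big(q^{\,n(d+\dim V-\delta-1)}\big)$$

on that stratum. The stratum has O(q^{nδ}) points. These constants are uniform in n and b, because twisting does not change Betti numbers.

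The order of 𝖧(k_n) is at least a constant times q^{nd}, and there are at most |π₁(G)_I| classes b. Therefore

$$\int_{\mathcal C_n\setminus\mathcal C_n^\circ}|f_n|^2=O(q^{-n}).\tag{6}$$

### Step 3: exact stability for large n

By (4) and (6), either ‖f_n − f_n^{st}‖ → 0 or ‖f_n^{st}‖ → 0. Apply Proposition 5 to a·f_n. Then either f_n = f_n^{st} for all large n, or f_n^{st} = 0 for all large n.

We exclude the second case using the local character expansion [HC, Ro]. Let π be an irreducible supercuspidal representation of G_b(F_n), and let X be regular semisimple in the Lie algebra. For small t, the value Θ_π(exp t²X) is a polynomial in |t|⁻¹, with constant term

$$(-1)^{\operatorname{rank}_{F_n}G_b}\,\deg(\pi)/\deg(\mathrm{St}).$$

Here deg is the formal degree and St is the Steinberg representation.

The sign $e(G_b)(-1)^{\operatorname{rank}_{F_n}G_b}$ does not depend on b, and the coefficients in (3) are positive. Take X elliptic. Then the constant terms of f_n at all members of the stable class of exp t²X are non-zero and have the same sign. So f_n^{st} ≠ 0 for every n, and f_n = f_n^{st} for all large n.

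### Step 4: return to F

Since Z is connected and anisotropic, H¹(F, G) surjects onto H¹(F, G_ad). So γ′ and γ″ define points of one stable class in 𝒞₁.

Let N be an even multiple of the degree of the splitting field of their centralizer. For n ≡ 1 mod N, the two elements remain elliptic over F_n, and the Kottwitz signs are unchanged. By Lemma 3,

$$e(G')\,\Theta_{O,n}(\gamma')-e(G'')\,\Theta_{O,n}(\gamma'')=\sum_i m_i\alpha_i^{\,n}\qquad(n\equiv1\bmod N),$$

with all α_i ≠ 0. By Step 3 this vanishes for all large such n. Group the terms by the value of α_i^N. A Vandermonde determinant then shows that the expression vanishes for n = 1. ∎

## 6. Proofs of Theorems B and A

### Proof of Theorem B

Let y be the barycentre of an alcove. It has level equal to the Coxeter number, and U_y(F) is the pro-unipotent radical of an Iwahori subgroup. The affine generic characters of Gross–Reeder are exactly the χ_o for rational stable pairs o = (y, μ). Let O be the orbit of such a pair. It is of alcove type.

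Let Z′ be the prime-to-p part of Z(F). The stabilizer of o in G(F) is Z′ × U_y(F). So π_o = ⊕_ω π(o, ω), where ω runs over the characters of Z′ and the π(o, ω) are the simple supercuspidal representations.

The reduction of the split maximal torus of G_ad acts simply transitively on the fibre of O over y. With Lemma 2, this shows that G_ad(F) is transitive on O(F). Hence, for fixed ω, the representations π(o, ω) with o ∈ O(F)/G(F) are the distinct members of one G_ad(F)-orbit Π.

By (3), the sum Σ_{π∈Π} Θ_π equals |Z′| times the ω-isotypic part of Θ_O under translation by Z′. Central translation preserves stable conjugacy. Theorem D and Arthur's theorem now give stability. Finally, any stable combination is G_ad(F)-invariant, so its coefficients are all equal. ∎

### Proof of Theorem A

We recall the construction in [K, §§2.3, 4.1]. The parameter gives an F-torus S, a character χ of S(F), and a class of admissible embeddings j: S → G′. Each j defined over L gives a stable pair o_j = (y_j, μ_j) of toral type. Write U_j = U_{y_j}.

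If j is defined over F, then π_j is compactly induced from the character

$$\hat\chi_j(j(t)u)=\chi(t)\,\epsilon_j(t)\,\chi_{o_j}(u)\qquad\text{of } jS(F)\,U_j(F),$$

where ε_j is a sign character. The packet consists of the π_j, one for each rational class of embeddings.

Kaletha's toral invariant assigns a sign f_j(α) to each symmetric root α. The sign is unchanged if it is computed in a reductive subgroup that contains jS and has α as a root. We use two facts, both proved in [K] without the bound (1).

* [K, Proposition 3.2.2(3)]. For an elliptic embedding j into a reductive group M, the sign
$$f_M(j)=e(M)\prod_{\alpha\in R(S,M)_{sym}/\Gamma}f_j(\alpha)$$
is invariant under stable conjugacy and inner twisting. Here Γ is the absolute Galois group of F.

* [K, Lemma 3.6.1]. If the root values of t ∈ S(F) have finite order prime to p, then ε_j(t) is the product of the f_j(α) over the symmetric orbits with α(t) ≠ 1.

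Let Z° be the connected centre of G. A *Jordan decomposition* of a strongly regular γ ∈ G′(F) is an expression γ = γ₀u in the F-points of its centralizer, where u is topologically unipotent and γ₀ has finite order prime to p modulo Z°. Given one, let J be the connected centralizer of γ₀ in G′.

**Lemma 7.** *If γ lies in some jS(F)U_j(F), then it has a Jordan decomposition. If γ = γ₀u is elliptic and c is any function on rational classes of embeddings, then*

$$\sum_{[j]}c(j)\,\Theta_{\pi_j}(\gamma)=\sum_{j:S\to J}c(j)\,(\chi\epsilon_j)(j^{-1}\gamma_0)\,\chi^J_{o_j}(u).\tag{7}$$

*On the right, j runs over the admissible F-embeddings with image in J, modulo conjugation by J(F)_{y_j,0+}, and χ^J is formed in J.*

*Proof.* Use bars for quotients by Z°. The torus $\bar S$ is tame and anisotropic over L. So $\bar S(F)=S_f\times\bar S(F)_{0+}$, where S_f is finite of order prime to p. Hence

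$$j\bar S(F)\,\bar U_j(F)=S_f\ltimes\bar U_j(F).$$

Suppose γ ∈ jS(F)U_j(F). The pro-p part of $\bar\gamma$ lies in $\bar U_j(F)$. By the Schur–Zassenhaus theorem, its prime-to-p part is $\bar U_j(F)$-conjugate into S_f. The map $U_j(F)\to\bar U_j(F)$ is onto, and lifting the pro-p part gives a Jordan decomposition.

Topologically unipotent elements of the tame torus Z°(F) lie in Z°(F)_{0+}. So every Jordan decomposition has u ∈ U_j(F). After conjugating j by U_j(F), we also have γ₀ ∈ jS(F), which means jS ⊂ J.

Suppose that g ∈ U_j(F) and that g⁻¹γ₀g also lies in jS(F). The quotient of g⁻¹γ₀g by γ₀ lies in the pro-p group jS(F)_{0+}. It has order prime to p, because a prime-to-p power of γ₀ is central. So it is trivial. Thus g lies in the centralizer of γ₀ in U_j(F), which is J(F)_{y_j,0+}.

By the Frobenius formula, the left side of (7) is the sum of $c(j)\hat\chi_j(\gamma)$ over all admissible F-embeddings j modulo U_j(F)-conjugacy. The preceding paragraphs identify its non-zero terms with those on the right side. ∎

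By Arthur's theorem, it suffices to prove Theorem A for elliptic γ′ and γ″. We may arrange that they are the same element γ of G(L). The two Frobenius maps then agree on its centralizer. If γ has no Jordan decomposition, both sides vanish. Otherwise fix one. The two Frobenius maps give inner forms J′ and J″ of J.

Group the admissible L-embeddings S → J into their finitely many J(L)-classes 𝔧. Only Frobenius-stable classes contribute to (7), and this condition is the same for J′ and J″. Such a class determines an element t_𝔧 = j⁻¹(γ₀) ∈ S(F) and an orbit O_𝔧 of toral type for J.

The stabilizer of o_j in J(L) is jS(L)J(L)_{y_j,0+}. This follows from (2) and the conditions on μ_j, as in Step 2 of Lemma 6; see also [K, Proposition 2.3.2]. By Lang's theorem, the embeddings from 𝔧 in the sum (7) therefore correspond bijectively to O_𝔧(F).

For an F-embedding j ∈ 𝔧, the second fact on toral invariants gives

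$$e(G')\,\epsilon_j(t_{\mathfrak j})=f_{G'}(j)\,f_{J'}(j)\,e(J').$$

By the first fact, the sign η_𝔧 = f_{G′}(j)f_{J′}(j) depends only on 𝔧, and it is the same for G″. So (7) becomes

$$S\Theta_{\varphi,G'}(\gamma)=\sum_{\mathfrak j}\eta_{\mathfrak j}\,\chi(t_{\mathfrak j})\cdot e(J')\,\Theta_{O_{\mathfrak j}}(u),$$

and likewise for G″. The element u is strongly regular and elliptic in J′ and J″. Theorem D, applied to J, shows that the two sums agree term by term. ∎

## 7. Proof of Theorem C

This section uses the proof of [K, Theorem 5.4.1], not only its statement. By Theorem A for H and Arthur's theorem, it suffices to treat elliptic γ. Lemma 7 applies to H as well, with the same torus Z°. So both sides vanish unless γ has a Jordan decomposition γ₀u. Fix one, and transport it to decompositions γ^H = γ₀^H u^H of the elements matching γ.

Kaletha's proof treats one γ at a time. It uses (1) to obtain three things.

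* **(K1)** A non-degenerate invariant form with all ⟨H_α, H_α⟩ units.
* **(K2)** The character formula [K, Proposition 5.1.1], in terms of Fourier transforms of orbital integrals evaluated at log u.
* **(K3)** The descent of transfer factors that leads to [K, (5.4.2)]. Write $\mathring\Delta$ for the transfer factor without Δ_IV. Given Langlands–Shelstad descent near γ₀, what is needed is that, for small t ∈ F^×,
$$\mathring\Delta(\gamma_0^Hu^H,\gamma_0u)=\mathring\Delta\big(\gamma_0^H\exp(t^2\log u^H),\ \gamma_0\exp(t^2\log u)\big).$$

The rest of that proof consists of the counting lemmas of [K, §5.3], Waldspurger's theorem that endoscopic transfer commutes with Fourier transform, and the identity [K, (5.4.3)]. These use the exponential only near 0, and need no restriction on p beyond p ∤ 2m and (K1).

We construct a substitute lg for log that is compatible with admissible isomorphisms of tori. We then prove (K1)–(K3) for it.

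### The form and the map lg

Let T₀ be a maximally split maximal torus of G, with splitting field E₀. We first find a function P ∈ O_{E₀}[X\*(T₀)] with these properties:

* P is invariant under W and Galois, and dP(1) = 0;
* its Hessian B at 1 is a perfect form on X_*(T₀) ⊗ O_{E₀};
* every B(α^∨, α^∨) is a unit.

The connection index N of the root system is prime to p. So X_*(T₀) ⊗ ℤ_(p) is the direct sum of the central part and the coroot lattices of the simple factors.

For each simple factor take the function Σ_ν(ν^N + ν^{−N}), where ν runs over the weights of a smallest non-trivial representation of the simply connected cover. The Dynkin index of this representation is 1 or 2 in the classical types. It is 2, 6, 6, 12, 60 for G₂, F₄, E₆, E₇, E₈. The Hessian is therefore a unit times the minimal invariant form. That form is perfect and takes unit values on coroots, since p is odd and very good.

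On the Lie algebra of Z°, the Moy–Prasad quotients of depths x and −x have equal dimension, because the eigenvalues of inertia on a lattice are stable under inversion. Pairing adapted bases gives an F-rational symmetric form that is perfect over O_{E₀}. As p is odd, it is the Hessian of an integral function on G/G_der with vanishing differential at 1.

Let P₁ be the sum of all these functions. Its Hessian is Galois-invariant. Since E₀/F is tame, there is z ∈ O_{E₀} of trace 1. Then P = Σ_{τ∈Gal(E₀/F)} τ(zP₁) has the required properties.

Let M be G^b, H, or the connected centralizer of γ₀ or γ₀^H in one of them. The Weyl group of M is contained in W, so P extends to an F-rational class function on M. This function is integral on the hyperspecial models of M over any splitting field containing E₀.

Its Hessian is an invariant form ⟨ , ⟩ on 𝔪 extending B. The form is perfect on these models, because ⟨X_α, X_{−α}⟩ = B(α^∨, α^∨)/2 for a Chevalley basis. This proves (K1).

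Let lg: M → 𝔪 be the gradient of P with respect to this form. It is an equivariant F-morphism with lg(1) = 0 and with differential the identity at 1. It maps each maximal torus T to its Lie algebra, by a formula independent of M. Over a splitting field of T it is given by integral power series, so it is injective on the topologically unipotent elements of T. It has two further properties.

**(L1)** *If u ∈ T is topologically unipotent and α(u) ≠ 1, then dα(lg u)/(α(u) − 1) is a principal unit.*

Indeed, the reflection in α negates the integral function dα∘lg. Since 2 is a unit, this function is divisible by α − 1 in the integral group algebra of X\*(T). The quotient takes the value 1 at the identity.

**(L2)** *Let y be the point of an admissible embedding S → M, and let u ∈ M(F) be regular semisimple and topologically unipotent. Then u ∈ M(F)_{y,r} if and only if lg u ∈ 𝔪(F)_{y,r}. In that case u and lg u have the same image in V_y.*

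Indeed, y is hyperspecial over E. So lg is a bijection M(E)_{y,r} → 𝔪(E)_{y,r} inducing the Moy–Prasad isomorphism. Suppose lg u = lg u′ with u′ ∈ M(E)_{y,r}, and let T be the maximal torus containing u. By injectivity and equivariance, u′ commutes with the Zariski-dense subgroup T(E) ∩ M(E)_y of T. So u′ ∈ T, and hence u′ = u.

By (L1), lg u is regular in Lie J. The stable classes matching u, and those matching lg u, are both parametrized by admissible embeddings of the centralizer of γ. So lg identifies these two sets of classes.

### Proof of (K2)

Extend ψ to a character of F that is trivial on the maximal ideal. Choose Y ∈ 𝔰(F)_{−r} representing χ on S(F)_{0+}. The possible choices form the coset Y + 𝔰(F)₀.

The form makes (Lie J)(F)_{y_j,0} and (Lie J)(F)_{y_j,0+} annihilators of each other. So, by (L2), the term χ^J_{o_j}(u) in (7) is the average of ψ⟨X, lg u⟩ over X ∈ jY + (Lie J)(F)_{y_j,0}. By the successive approximation in [K, Lemmas 2.3.3–2.3.5], this equals the average over the J(F)_{y_j,0+}-conjugates of j(Y + 𝔰(F)₀).

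For the measures of [K, §5.1],

$$\operatorname{vol}\big(J(F)_{y_j,0+}/jS(F)_{0+}\big)^{-1}=q^{|R(S,J)|/2m}=D_J(jY).$$

Summing the terms χ^J_{o_j}(u) over the J(F)-class of j therefore gives the average, over Y′ ∈ Y + 𝔰(F)₀, of

$$D_J(jY')\,\hat\mu^J_{jY'}(\lg u).$$

Also D_J(lg u) = D_{G^b}(γ), by (L1).

Hence (7) is the formula of [K, Proposition 5.1.1], with lg in place of log, averaged over the choices of Y. The same holds for H, with the same coset. The remainder of Kaletha's proof is valid for each choice of Y, so the averaged formula suffices.

### Proof of (K3)

The factors Δ_I and Δ_{III₁} depend only on the tori and the admissible isomorphism, so they agree on the two sides.

Since p is odd, each quadratic extension F_α/F_{±α} is tame, even if the centralizer T of γ is wild. We may therefore choose χ-data with values in the fourth roots of unity. Such χ-data are trivial on principal units and on squares from F^×. By (L1), the factors Δ_II agree.

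The factor Δ_{III₂} is a character ⟨𝐚, ·⟩ of T(F). The cocycle 𝐚 is defined by ᴸη∘ξ_H = 𝐚·ξ_G, where ξ_H and ξ_G are the L-embeddings of T given by the χ-data [LS, §3.5]. It remains to show that ⟨𝐚, u⟩ = 1.

Conjugate ᴸη so that the Galois-stable pinning of Ĥ consists of vectors from a Chevalley system of Ĝ. Write

$${}^L\eta(w)=x(w)\,n(w)\rtimes w,$$

with x(w) ∈ T̂ and n(w) in the Tits group, both trivial on wild inertia. The element n(w) ⋊ w permutes the Chevalley vectors up to sign. So every simple root of Ĥ takes the value ±1 on x(w), and x(w)² ∈ Z(Ĥ).

The cochains defining ξ_H and ξ_G take values in the group generated by T̂[4] and the Tits group. That group meets T̂ in T̂[4]. Hence 𝐚⁴ = x⁴ is a cocycle with values in Z(Ĥ) that is trivial on wild inertia. A further power of its class, with exponent prime to p, is unramified.

It follows that a prime-to-p power of ⟨𝐚, ·⟩ factors through the Kottwitz homomorphism H(F) → π₁(H)_I. The group π₁(H) has no p-torsion, because p is very good and the roots of Ĥ form a closed subsystem of those of Ĝ. Since inertia acts tamely, π₁(H)_I has no p-torsion either. The topologically unipotent element u^H therefore has trivial image in it.

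So ⟨𝐚, u⟩ has order prime to p. It also has p-power order, since u is topologically unipotent. Hence it equals 1. This proves (K3), and with it Theorem C. ∎

## References

Numbered references to [K] follow the first arXiv version.

* [A] J. Arthur, *On local character relations*, Selecta Math. 2 (1996).
* [AHKO] M. Adrian, G. Henniart, E. Kaplan, M. Oi, *Simple supercuspidal L-packets of split special orthogonal groups over dyadic fields*.
* [B] A. Beilinson, *Constructible sheaves are holonomic*, Selecta Math. 22 (2016).
* [BS] B. Bhatt, P. Scholze, *Projectivity of the Witt vector affine Grassmannian*, Invent. Math. 209 (2017).
* [CF] S. Cotner, T. Feng, *Local Langlands functoriality for Yu's supercuspidals I, II*, arXiv:2609.16381, arXiv:2609.16387.
* [FKS] J. Fintzen, T. Kaletha, L. Spice, *A twisted Yu construction, Harish-Chandra characters, and endoscopy*, Duke Math. J. 172 (2023).
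* [Fu] C. Fu, *Stability of elliptic Fargues–Scholze L-packets*, arXiv:2501.00652.
* [GR] B. Gross, M. Reeder, *Arithmetic invariants of discrete Langlands parameters*, Duke Math. J. 154 (2010).
* [HC] Harish-Chandra, *Admissible invariant distributions on reductive p-adic groups*, AMS University Lecture Series 16 (1999).
* [HKW] D. Hansen, T. Kaletha, J. Weinstein, *On the Kottwitz conjecture for local shtuka spaces*, Forum Math. Pi 10 (2022).
* [HO] G. Henniart, M. Oi, *Simple supercuspidal L-packets of symplectic groups over dyadic fields*.
* [K] T. Kaletha, *Epipelagic L-packets and rectifying characters*, Invent. Math. 202 (2015); arXiv:1209.1720.
* [K13] T. Kaletha, *Simple wild L-packets*, J. Inst. Math. Jussieu 12 (2013).
* [K19] T. Kaletha, *Regular supercuspidal representations*, J. Amer. Math. Soc. 32 (2019).
* [KV12] D. Kazhdan, Y. Varshavsky, *On endoscopic transfer of Deligne–Lusztig functions*, Duke Math. J. 161 (2012).
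* [KV25] D. Kazhdan, Y. Varshavsky, *Endoscopic decomposition of elliptic Fargues–Scholze L-packets*, arXiv:2503.00621.
* [La] G. Laumon, *Transformation de Fourier, constantes d'équations fonctionnelles et conjecture de Weil*, Publ. Math. IHÉS 65 (1987).
* [LS] R. Langlands, D. Shelstad, *On the definition of transfer factors*, Math. Ann. 278 (1987).
* [O] M. Oi, *Simple supercuspidal L-packets of quasi-split classical groups*, arXiv:1805.01400.
* [Ro] J. Rogawski, *An application of the building to orbital integrals*, Compositio Math. 42 (1981).
* [RY] M. Reeder, J.-K. Yu, *Epipelagic representations and invariant theory*, J. Amer. Math. Soc. 27 (2014).
* [SS] P. Schneider, U. Stuhler, *Representation theory and sheaves on the Bruhat–Tits building*, Publ. Math. IHÉS 85 (1997).
* [T] G. K.-F. Tam, *Endoscopic liftings and parameters of epipelagic representations for classical groups*, arXiv:2609.28189.
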